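\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{indentfirst}

\theoremstyle{definition}
\newtheorem{propos}{Proposition}
\numberwithin{propos}{section}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\title{Lyapunov exponents of Gaussian recurrences and determinants of non-Hermitian band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute all Lyapunov exponents of a linear recurrence of any order $d$ whose coefficients are independent real or complex Gaussian matrices of any size. For complex scalar coefficients they are ratios of Hankel determinants of zeta values, and the largest equals $\zeta(d+1)/(2\zeta(d))$. This gives the exact growth rate of the determinant of a non-Hermitian Gaussian band matrix for every fixed bandwidth. The method is to adjoin a positive definite matrix to a frame of solutions and to find the stationary law of the enlarged system from a star-triangle identity.
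\end{abstract}

\section{Introduction}

Throughout, $\F$ is $\mathbb R$ or $\mathbb C$, and $\theta=\frac12$ or $\theta=1$ respectively. A standard Gaussian variable in $\F$ has density proportional to $e^{-\theta|g|^2}$. A matrix is called {\it Gaussian} if its entries are independent variables of this kind.

Fix integers $N,d\ge1$ and put $D=Nd$. Let $G_{n,j}$, for $n\ge1$ and $0\le j\le d$, be independent Gaussian $N\times N$ matrices. We study the recurrence
\begin{equation}\label{rec}
G_{n,0}x_n+G_{n,1}x_{n+1}+\ldots+G_{n,d}x_{n+d}=0,\qquad x_n\in\F^N.
\end{equation}
It describes the kernel of an infinite band matrix with independent entries. The case $N=1$ is the ordinary band matrix, and the case $d=2$ is the block tridiagonal one.

Let $A_n\in GL_D(\F)$ be the matrix taking $(x_n,\ldots,x_{n+d-1})$ to $(x_{n+1},\ldots,x_{n+d})$. The $A_n$ are independent and identically distributed, and $\log\|A_n^{\pm1}\|$ is integrable. The {\it Lyapunov exponents} $\gamma_1\ge\ldots\ge\gamma_D$ are defined by the almost sure limits
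$$L_k=\gamma_1+\ldots+\gamma_k=\lim_{n\to\infty}\frac1n\log\|\wedge^k(A_n\cdots A_1)\|.$$
We set $L_0=0$. Conjugating $A_n^{-1}$ by the reversal of the $d$ blocks amounts to reversing the order of the coefficients in~(\ref{rec}). Hence the singular values of $A_n\cdots A_1$ and of its inverse have the same law, and
\begin{equation}\label{sym}
\gamma_{D+1-k}=-\gamma_k,\qquad L_{D-k}=L_k.
\end{equation}
The problem is therefore to find $L_k$ for $k\le D/2$.

To a partition $\lambda=(\lambda_1\ge\ldots\ge\lambda_k\ge0)$ we attach the numbers
$$m_i=\lambda_i+\theta(k+1-i),\qquad 1\le i\le k,$$
and the positive weight
$$W_\lambda=\prod_{i<j}(m_i-m_j)^{2\theta}\ \prod_{i=1}^k\frac{\Gamma(m_i)}{\Gamma(m_i+1-\theta)}\left(\frac{\Gamma(m_i)}{\Gamma(m_i+\theta N)}\right)^{d}.$$
With $\psi=\Gamma'/\Gamma$, the main result reads as follows.

\begin{theorem}\label{main}
For $1\le k\le D/2$ one has
$$\gamma_1+\ldots+\gamma_k=\frac{\sum_\lambda W_\lambda\sum_{i=1}^k\bigl(\psi(m_i+\theta N)-\psi(m_i)\bigr)}{2\sum_\lambda W_\lambda}.$$
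Both sums run over the partitions with at most $k$ parts, and both converge.
\end{theorem}

For scalar coefficients the answer simplifies. Put $H_0(s)=1$ and
$$H_k(s)=\det\bigl(\zeta(s-a-b)\bigr)_{a,b=0}^{k-1}.$$

\begin{theorem}\label{scalar}
Let $N=1$.

(a) If $\F=\mathbb C$ and $1\le k\le d/2$, then
$$\gamma_k=\frac{H_k(d+1)\,H_{k-1}(d-1)}{2\,H_k(d)\,H_{k-1}(d)}.$$
In particular, $\gamma_1=\zeta(d+1)/(2\zeta(d))$ for every $d\ge2$.

(b) If $\F=\mathbb R$ and $d=2$, then $\gamma_1=\pi/6$.
\end{theorem}

Now write $d=p+q$ with $p,q\ge0$. Let $T_n$ be the matrix with $n\times n$ blocks whose block $(i,j)$ is $G_{i,j-i+p}$ when $-p\le j-i\le q$ and is zero otherwise.

\begin{theorem}\label{band}
Almost surely the following holds.

(a) For all $p$ and $q$,
$$\lim_{n\to\infty}\frac1n\log|\det T_n|=L_{N\min(p,q)}+\frac12\sum_{i=1}^N\bigl(\psi(\theta i)-\log\theta\bigr).$$

(b) If $q=0$, the condition number satisfies $\frac1n\log\bigl(\|T_n\|\,\|T_n^{-1}\|\bigr)\to\gamma_1$.
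\end{theorem}

For instance, a tridiagonal matrix with independent $\mathcal N(0,1)$ entries satisfies $|\det T_n|^{1/n}\to2^{-1/2}e^{\pi/6+\psi(1)/2}=0.8944\ldots$

Kingman~\cite{king} singled out the calculation of such growth constants as the foremost unsolved problem of subadditive ergodic theory. To our knowledge, three extreme cases of~(\ref{rec}) were accessible before. For $d=1$ the law of $A_n$ is invariant under rotations, and the method of Newman~\cite{new} and Forrester~\cite{for} gives all the exponents. This invariance is lost when $d\ge2$. For $N=1$ and $d=2$ the ratio $|x_{n+1}/x_n|^2$ leads to a random continued fraction whose law was found by Asci, Letac and Piccioni~\cite{alp}, so this case of Theorem~\ref{main} can also be derived from their work. A matrix version of their continued fraction appears in~\cite{hm}.

The third case is that of infinite order. Viswanath and Trefethen~\cite{vt} proved that the condition number of a full real triangular Gaussian matrix is $2^{n+o(n)}$, and Theorem~\ref{band}(b) is the corresponding statement for each finite bandwidth. The two agree in the limit. Indeed, $\Gamma(m)/\Gamma(m+\theta N)$ is strictly decreasing, so the term $\lambda=0$ dominates in Theorem~\ref{main} as $d\to\infty$. Thus $\gamma_k\to\frac12(\psi(\theta k+\theta N)-\psi(\theta k))$, which is $\log2$ for $\F=\mathbb R$ and $N=k=1$.

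Among related models, second order Gaussian recurrences with leading coefficient $1$ were treated numerically in~\cite{wt}. Shapiro~\cite{sha} studied a chiral band matrix at zero energy by reducing it to a product of Gaussian matrices. Grabsch~\cite{gra} recently obtained the Lyapunov spectrum of a multichannel disordered Schr\"odinger equation. For non-Hermitian band matrices, Han~\cite{han1,han2} proved the circular law when the bandwidth tends to infinity, which requires the leading term of $\log|\det(T_n-z)|$. His results allow general entries and shifts $z$. Ours are confined to Gaussian entries and $z=0$, but they are exact at every bandwidth and give each exponent separately.

We follow $k$ solutions of~(\ref{rec}) at once and record, along with their current values, the Gram matrix accumulated by their past values. Modulo the action of $GL_k(\F)$, this enlarged system has a stationary density which is a product of powers of determinants. Section~\ref{secstar} contains the integral identity responsible for this, and Section~\ref{secmu} expresses $L_k$ through the stationary measure. The resulting integral is evaluated in Section~\ref{seccomp}. The last two sections deduce Theorems~\ref{scalar} and~\ref{band}.

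\section{The star-triangle identity}\label{secstar}

Let $M$ be the space of $N\times k$ matrices over $\F$, and let $\Pos$ be the cone of positive definite self-adjoint $k\times k$ matrices. Lebesgue measures on them are denoted by $\mathrm dx$ and $\mathrm dU$. For $g\in GL_k(\F)$ the map $x\mapsto xg$ multiplies $\mathrm dx$ by $|\det g|^{2\theta N}$.

Both lemmas of this section rest on classical properties of the matrix $t$-distribution (see~\cite{dic}). We include their proofs.

\begin{lemma}\label{cauchy}
Let $G$ and $Y$ be independent Gaussian matrices of sizes $N\times N$ and $N\times k$, and let $S\in\Pos$. Then $G^{-1}YS^{1/2}$ has density
$$\rho(S,x)=c\,\frac{(\det S)^{\theta k}}{\det(S+x^*x)^{\theta(N+k)}},$$
where $c$ depends only on $\F$, $N$ and $k$.
\end{lemma}
\begin{proof}
Conditioning on $G$ shows that the density of $G^{-1}Y$ at $y$ is proportional to
$$\int|\det G|^{2\theta k}\,e^{-\theta\tr G(I+yy^*)G^*}\dd G.$$
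Replacing $G$ by $G(I+yy^*)^{-1/2}$, we see that this is a constant multiple of $\det(I+yy^*)^{-\theta(N+k)}=\det(I+y^*y)^{-\theta(N+k)}$. It remains to put $x=yS^{1/2}$.
\end{proof}

For $k=1$ the next lemma is Euler's beta integral after a fractional linear substitution. Identities of this shape are known in physics as star-triangle relations (see~\cite{zam}).

\begin{lemma}\label{star}
For $V,S\in\Pos$ one has
$$c\int\limits_{x^*x<V}\frac{\det(V-x^*x)^{\theta-1}}{\det(S+x^*x)^{\theta(N+k)}}\dd x=\frac{(\det V)^{\theta N+\theta-1}}{(\det S)^{\theta k}\det(V+S)^{\theta N}}.$$
\end{lemma}
\begin{proof}
Replacing $(V,S)$ by $(g^*Vg,g^*Sg)$ multiplies both sides by $|\det g|^{2(\theta-1-\theta k)}$. We may therefore take $V=I$.

The map $y=x(I-x^*x)^{-1/2}$ is a diffeomorphism of $\{x^*x<I\}$ onto $M$. It keeps the singular vectors and sends each squared singular value $t_i$ to $t_i/(1-t_i)$. Here $1\le i\le r=\min(N,k)$. The radial part of Lebesgue measure on $M$ is proportional to
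$$\prod_{i<j}|t_i-t_j|^{2\theta}\prod_i t_i^{\theta(|N-k|+1)-1}\dd t_i.$$
Under our map it is divided by the product of the $1-t_i$, each raised to the power
$$2\theta(r-1)+\bigl(\theta(|N-k|+1)-1\bigr)+2=\theta(N+k-1)+1.$$
Hence $\mathrm dy=\det(I-x^*x)^{-\theta(N+k-1)-1}\dd x$.

Put $R=I-(I+S)^{-1}\in\Pos$, so that $\det R=\det S/\det(I+S)$. Since $y^*y=(I-x^*x)^{-1}-I$, we have
$$R+y^*y=(I-x^*x)^{-1}(S+x^*x)(I+S)^{-1}.$$
The equality $\int\rho(R,y)\dd y=1$ thus becomes
$$c\,(\det S)^{\theta k}\det(I+S)^{\theta N}\int\limits_{x^*x<I}\frac{\det(I-x^*x)^{\theta-1}}{\det(S+x^*x)^{\theta(N+k)}}\dd x=1,$$
as required.
\end{proof}

\section{The measure $\mu$}\label{secmu}

Fix $1\le k\le D/2$. Placing $k$ solutions of~(\ref{rec}) side by side, we regard the $x_n$ as elements of $M$. Given also $U\in\Pos$, put
$$U_n=U+\sum_{j=1}^nx_j^*x_j,\qquad S_n=\sum_{j=n+1}^{n+d}x_j^*x_j\qquad(n\ge0).$$
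Let $X$ be the $D\times k$ matrix with blocks $x_1,\ldots,x_d$. Then $S_n$ is the Gram matrix of the columns of $A_n\cdots A_1X$, so that
\begin{equation}\label{gram}
\det S_n=\|\wedge^k(A_n\cdots A_1X)\|^2.
\end{equation}
We discard the null set of $X$ with rank less than $k$. By Lemma~\ref{cauchy}, the density of $x_{d+1}$ for given $X$ is $\rho(S_0,x_{d+1})$.

The group $GL_k(\F)$ acts by $U\mapsto g^*Ug$ and $x_j\mapsto x_jg$, and this action commutes with the recurrence. The invariant measure on $\Pos$ is
$$\sigma(\mathrm dU)=(\det U)^{-\theta(k-1)-1}\dd U.$$
It is the image under $g\mapsto g^*g$ of a Haar measure $\mathrm dg$, which is both left and right invariant. Define
$$F(U;x_1,\ldots,x_d)=\left(\frac{\det U}{\det S_0}\right)^{\theta k}\prod_{j=1}^d(\det U_j)^{-\theta N}.$$
The expressions $F(U;X)\dd X$ and $\rho(S_0,x_{d+1})\dd x_{d+1}$ are invariant under the group.

\begin{propos}\label{inv}
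The map $(U;x_1,\ldots,x_{d+1})\mapsto(U_1;x_2,\ldots,x_{d+1})$ takes the measure
$$F(U;x_1,\ldots,x_d)\,\rho(S_0,x_{d+1})\,\sigma(\mathrm dU)\dd x_1\cdots\mathrm dx_{d+1}$$
to the measure $F(U_1;x_2,\ldots,x_{d+1})\,\sigma(\mathrm dU_1)\dd x_2\cdots\mathrm dx_{d+1}$.
\end{propos}
\begin{proof}
Use $U_1=U+x_1^*x_1$ as a coordinate in place of $U$. This preserves Lebesgue measure, and the new coordinates range over $x_1^*x_1<U_1$. In the first measure the powers of $\det S_0$ cancel, and $S_0+x_{d+1}^*x_{d+1}=S_1+x_1^*x_1$. Its Lebesgue density is therefore
$$c\,\frac{\det(U_1-x_1^*x_1)^{\theta-1}}{\det(S_1+x_1^*x_1)^{\theta(N+k)}}\prod_{j=1}^d(\det U_j)^{-\theta N}.$$
In the new coordinates $S_1$ and $U_1,\ldots,U_d$ do not involve $x_1$. Integrate over $x_1$ by Lemma~\ref{star}. As $U_1+S_1=U_{d+1}$, the result is
$$\frac{(\det U_1)^{\theta-1}}{(\det S_1)^{\theta k}}\prod_{j=2}^{d+1}(\det U_j)^{-\theta N}.$$
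This is the Lebesgue density of the second measure.
\end{proof}

The measure $F\,\sigma(\mathrm dU)\dd X$ is infinite because of its invariance. To pass to the quotient we set $U=I$ and define, for $t\ge0$,
$$Z(t)=\int\det(I+x_1^*x_1)^{-t}\,F(I;X)\dd X.$$
When $Z(0)$ is finite, let $\mu$ be the probability measure $Z(0)^{-1}F(I;X)\dd X$. The two hypotheses of the next theorem are verified in Section~\ref{seccomp}.

\begin{theorem}\label{furst}
Suppose that $Z(0)$ is finite and that $\log\det(I+x_1^*x_1)$ is $\mu$-integrable. Then
$$2L_k=\int\log\det(I+x_1^*x_1)\dd\mu.$$
\end{theorem}
\begin{proof}
Let $U=I$, and let $X$ have law $\mu$ and be independent of the coefficients. Denote by $\omega_n$ the $GL_k(\F)$-orbit of $(U_n;x_{n+1},\ldots,x_{n+d})$. It is a function of $\omega_{n-1}$ and $A_n$, so $(\omega_n)$ is a Markov chain.

We claim that this chain is stationary. Let $h\ge0$ be a measurable invariant function on $\Pos\times M^d$. Choose $\chi\ge0$ on $\Pos$ with $\int\chi\dd\sigma=1$. By left invariance,
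\begin{equation}\label{haar}
\int\chi(g^*Bg)\dd g=1\quad\text{for every }B\in\Pos.
\end{equation}
Integrate $h(U_1;x_2,\ldots,x_{d+1})\chi(U_1)$ against the two measures of Proposition~\ref{inv}. In the first integral substitute $U=g^*g$ and $x_j=y_jg$. Then $g$ remains only in the factor $\chi(g^*(I+y_1^*y_1)g)$, and by~(\ref{haar}) the integral is $Z(0)\,\E h(\omega_1)$. In the second substitute $U_1=g^*g$ and $x_j=y_jg$, which gives $Z(0)\,\E h(\omega_0)$. The two integrals are equal, and the claim follows.

The variables
$$\xi_n=\log\frac{\det U_{n+1}}{\det U_n},\qquad\eta_n=\log\frac{\det S_n}{\det U_n}$$
are fixed functions of $\omega_n$, and
$$\log\det S_n=\xi_0+\ldots+\xi_{n-1}+\eta_n.$$
The $\eta_n$ have a common law, so $\eta_n/n\to0$ in probability. By the ergodic theorem, $\frac1n\log\det S_n$ then converges in probability to a random variable with mean $\E\xi_0$.

On the other hand, apply Oseledets' theorem~\cite{ose} to the matrices $\wedge^kA_n$. Almost surely all vectors outside a proper subspace of $\wedge^k\F^D$ have growth rate $L_k$. Decomposable vectors span $\wedge^k\F^D$, so the matrices $X$ with $\wedge^kX$ in that subspace form a Lebesgue null set. Since $X$ has a density and is independent of the $A_n$, formula~(\ref{gram}) gives $\frac1n\log\det S_n\to2L_k$ almost surely. Hence $2L_k=\E\xi_0$.
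\end{proof}

\section{Computation of the integrals $Z(t)$}\label{seccomp}

For $Y\in\Pos$ let $\delta_i(Y)$ be the upper left $i\times i$ minor, with $\delta_0=1$. For $s\in\mathbb R^k$ the {\it power function} is
$$\Delta_s(Y)=\prod_{i=1}^k\left(\frac{\delta_i(Y)}{\delta_{i-1}(Y)}\right)^{s_i}.$$
For $m\in(0,\infty)^k$ put $e_m(U)=\Delta_s(U^{-1})$, where $s_i=m_i+\theta(i-1)$. If $m+t$ denotes the vector with coordinates $m_i+t$, then $e_{m+t}(U)=(\det U)^{-t}e_m(U)$. The $e_m$ are eigenfunctions of the step from $U_{j-1}$ to $U_j$.

\begin{lemma}\label{eigen}
For $U\in\Pos$ one has
$$\int_M\frac{e_m(U+x^*x)}{\det(U+x^*x)^{\theta N}}\dd x=\Lambda(m)\,e_m(U),\qquad\Lambda(m)=\pi^{\theta Nk}\prod_{i=1}^k\frac{\Gamma(m_i)}{\Gamma(m_i+\theta N)}.$$
\end{lemma}
\begin{proof}
Write $U=g^*g$ with $g$ lower triangular. Then $e_m(g^*Bg)=e_m(U)e_m(B)$ for all $B\in\Pos$, and the substitution $x=yg$ reduces the claim to $U=I$.

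Let $y_1,\ldots,y_k\in\F^N$ be the columns of $y$. Put $B_i=I+\sum_{j>i}y_jy_j^*$ and $R_i=\det B_i$. Then $R_i$ is also the lower right minor of $I+y^*y$ of size $k-i$. Jacobi's formula for the minors of an inverse gives $\delta_i((I+y^*y)^{-1})=R_i/R_0$.

Make the triangular substitution $y_i=B_i^{1/2}w_i$. We have $R_{i-1}/R_i=1+|w_i|^2$, and the Jacobian is
$$\prod_{i=1}^kR_i^\theta=\prod_{i=1}^k(1+|w_i|^2)^{\theta(i-1)}.$$
The integral becomes
$$\prod_{i=1}^k\int_{\F^N}(1+|w|^2)^{-m_i-\theta N}\dd w.$$
This equals $\Lambda(m)$, since $\F^N$ has real dimension $2\theta N$.
\end{proof}

To apply the lemma we expand the factor $(\det S_0)^{-\theta k}$ of $F$. Let $\phi_\lambda(Y)$ be the average of $\Delta_\lambda(u^*Yu)$ over $u$ in $O(k)$ or $U(k)$, according to the field. It is the zonal polynomial $C_\lambda(Y)/C_\lambda(I)$ for $\F=\mathbb R$ and the Schur polynomial $s_\lambda(Y)/s_\lambda(I)$ for $\F=\mathbb C$ (see~\cite[Chapter XI]{fk}). From now on $m$ is attached to $\lambda$ as in the introduction.

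\begin{lemma}\label{binom}
For $0<Y<I$ one has $\det(I-Y)^{-\theta k}=\sum_\lambda b_\lambda\phi_\lambda(Y)$, where
$$b_\lambda=b\prod_{i<j}(m_i-m_j)^{2\theta}\prod_{i=1}^k\frac{\Gamma(m_i)}{\Gamma(m_i+1-\theta)}$$
and $b>0$ does not depend on $\lambda$.
\end{lemma}
\begin{proof}
For $\F=\mathbb C$ the Cauchy identity gives the expansion with $b_\lambda=s_\lambda(I)^2$, and we apply Weyl's dimension formula.

For $\F=\mathbb R$ we use two standard formulas~\cite[Sections 7.2, 7.3]{mui}:
$$\det(I-Y)^{-a}=\sum_\lambda(a)_\lambda\frac{C_\lambda(Y)}{|\lambda|!},\qquad\frac{C_\lambda(I)}{|\lambda|!}=4^{|\lambda|}\,(k/2)_\lambda\,\frac{\prod_{i<j}(l_i-l_j)}{\prod_il_i!}.$$
Here $(a)_\lambda=\prod_i(a-\frac{i-1}2)_{\lambda_i}$ and $l_i=2\lambda_i+k-i=2m_i-1$ for $1\le i\le k$. (The last fraction is unaffected by zero parts of $\lambda$.) Up to factors independent of $\lambda$, the number $(k/2)_\lambda$ is $\prod_i\Gamma(m_i)$, and by the duplication formula $\prod_il_i!$ is $4^{|\lambda|}\prod_i\Gamma(m_i)\Gamma(m_i+\frac12)$. Taking $a=k/2$ gives the claim.
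\end{proof}

\begin{propos}\label{zt}
For $t\ge0$ one has $Z(t)=\sum_\lambda b_\lambda\,\Lambda(m)^{d-1}\Lambda(m+t)$.
\end{propos}
\begin{proof}
With $U=I$ we have $S_0=U_d-I$ and $0<U_d^{-1}<I$. By Lemma~\ref{binom},
$$(\det S_0)^{-\theta k}=(\det U_d)^{-\theta k}\sum_\lambda b_\lambda\phi_\lambda(U_d^{-1}).$$
All terms are positive, so we may integrate them one at a time. The remaining factors in the integrand of $Z(t)$ are invariant under $X\mapsto Xu$ for orthogonal or unitary $u$. Hence $\phi_\lambda$ may be replaced by $\Delta_\lambda$. Since $\lambda_i+\theta k=m_i+\theta(i-1)$, we have $(\det U_d)^{-\theta k}\Delta_\lambda(U_d^{-1})=e_m(U_d)$. Thus
$$Z(t)=\sum_\lambda b_\lambda\int(\det U_1)^{-t}\,e_m(U_d)\prod_{j=1}^d(\det U_j)^{-\theta N}\dd x_j.$$
By Lemma~\ref{eigen}, integrating over $x_d,\ldots,x_2$ in this order turns $e_m(U_d)$ into $\Lambda(m)^{d-1}e_m(U_1)$. The same lemma with $m+t$ in place of $m$ evaluates the last integral, over $x_1$, as $\Lambda(m+t)$.
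\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
The term $b_\lambda\Lambda(m)^d$ of $Z(0)$ is a constant multiple of $W_\lambda$. We have $m_i\ge\theta$, and $0<m_i-m_j<m_i$ for $i<j$. By Stirling's formula, $W_\lambda$ is at most a constant times
$$\prod_{i=1}^km_i^{2\theta(k-i)+\theta-1-\theta D}.$$
As $2k\le D$, every exponent is at most $-1-\theta$. Hence $\sum W_\lambda$ and $Z(0)$ are finite. The differences $\psi(m_i+\theta N)-\psi(m_i)$ are bounded, so the numerator in the theorem converges too.

For $a\ge1$ the quotient $(1-a^{-t})/t$ increases to $\log a$ as $t\downarrow0$. By Lemma~\ref{eigen} with $U=I$, the quotient $(\Lambda(m)-\Lambda(m+t))/t$ is likewise nonnegative and increases. Apply monotone convergence to both expressions for $(Z(0)-Z(t))/t$. We obtain
$$Z(0)\int\log\det(I+x_1^*x_1)\dd\mu=\sum_\lambda b_\lambda\Lambda(m)^d\sum_{i=1}^k\bigl(\psi(m_i+\theta N)-\psi(m_i)\bigr).$$
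The right-hand side is finite, so Theorem~\ref{furst} applies and completes the proof.
\end{proof}

\section{Scalar coefficients}

In this section $N=1$.

\begin{proof}[Proof of Theorem~\ref{scalar}.]
(a) Here $m_1>\ldots>m_k$ are arbitrary positive integers, and
$$W_\lambda=\prod_{i<j}(m_i-m_j)^2\prod_im_i^{-d},\qquad\psi(m_i+1)-\psi(m_i)=\frac1{m_i}.$$
Write $[a_1,\ldots,a_r]$ for the minor of the matrix $(\zeta(d-a-b))_{a,b}$ with rows $a_1,\ldots,a_r$ and columns $0,\ldots,r-1$. Only indices $a,b\le k-1$ will occur, so all arguments of $\zeta$ are at least $2$.

The Cauchy--Binet formula gives $\sum W_\lambda=[0,\ldots,k-1]=H_k(d)$, as was observed by Monien~\cite{mon}. Next, the product of $\sum_jm_j^{-1}$ and the Vandermonde determinant $\det(m_j^a)_{0\le a<k}$ is the sum of the $k$ determinants obtained by lowering the exponent in one row. Only the row $a=0$ gives a nonzero term. Using Cauchy--Binet again, we get from Theorem~\ref{main}
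$$2L_k=\frac{[-1,1,2,\ldots,k-1]}{[0,1,2,\ldots,k-1]}.$$
This settles $k=1$. For $k\ge2$ let $J$ stand for the list $1,\ldots,k-2$. The three-term Pl\"ucker relation reads
$$[-1,J,k-1]\,[0,J]-[0,J,k-1]\,[-1,J]=[-1,0,J]\,[J,k-1].$$
Its right-hand side is $H_k(d+1)H_{k-1}(d-1)$. After division by $[0,J,k-1]\,[0,J]=H_k(d)H_{k-1}(d)$, its left-hand side becomes $2L_k-2L_{k-1}=2\gamma_k$.

(b) Put $f(s)=\Gamma(s+\frac12)^3/\Gamma(s+1)^3$. Theorem~\ref{main} states that
$$\gamma_1=-\frac{\sum_{j\ge0}f'(j)}{6\sum_{j\ge0}f(j)}.$$
The reflection formula gives $f(-\frac12-s)=-f(s)\cot^3\pi s$. Consequently the function $h(s)=f(s)(\cot\pi s+\cot^2\pi s)$ satisfies $h(-\frac12-s)=-h(s)$. In the half-plane $\operatorname{Re}s\ge-\frac14$ the function $f$ is holomorphic and is $O(|s|^{-3/2})$. So the integral of $h$ over the line $\operatorname{Re}s=-\frac14$ converges, and it vanishes by symmetry. Close the contour on the right by arcs $|s|=n+\frac12$, on which $\cot\pi s$ is uniformly bounded. The sum of the residues is then zero:
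$$\sum_{j\ge0}\left(\frac{f(j)}\pi+\frac{f'(j)}{\pi^2}\right)=0.$$
Hence $\gamma_1=\pi/6$.
\end{proof}

\section{Band matrices}

To pass from~(\ref{rec}) to finite matrices we need to know that a fixed minor of $A_n\cdots A_1$ grows at the maximal rate.

\begin{lemma}\label{minor}
Let $1\le k\le D$, and let $V,V'$ be fixed $D\times k$ matrices of rank $k$. Then almost surely
$$\frac1n\log|\det(V'^*A_n\cdots A_1V)|\to L_k.$$
\end{lemma}
\begin{proof}
The first $d$ equations~(\ref{rec}) show that $B=A_d\cdots A_1$ equals $-C_-^{-1}C_+$. Here $C_-$ and $C_+$ are block lower and block upper triangular, with independent Gaussian blocks. By the $LU$ decomposition, matrices of this form are dense among all $D\times D$ matrices. For $n>2d$ write similarly $B'=A_n\cdots A_{n-d+1}=-(C'_-)^{-1}C'_+$.

For an endomorphism $Q$ of $\wedge^k\F^D$ consider the scalar
$$P_Q=(\det C_-\det C_-')^k\cdot\wedge^k(V'^*B')\;Q\;\wedge^k(BV).$$
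It is a polynomial in the Gaussian entries of $C_\pm$ and $C'_\pm$, of degree at most some $r$ independent of $Q$ and $n$. The linear map $Q\mapsto P_Q$ is injective, by the density just noted and because decomposable vectors span $\wedge^k\F^D$. Therefore $\|P_Q\|_{L^2}$ and $\|Q\|$ are equivalent norms.

The Carbery--Wright inequality~\cite{cw} states that a nonzero polynomial $P$ of degree at most $r$ in Gaussian variables satisfies $\mathbb P(|P|\le\alpha\|P\|_{L^2})\le\mathrm{const}\cdot r\alpha^{1/r}$ for all $\alpha>0$. Together with Chebyshev's inequality it shows that, for each $\varepsilon>0$, the probability of $\bigl|\log|P_Q|-\log\|Q\|\bigr|>\varepsilon n$ is exponentially small in $n$, uniformly in $Q\ne0$. The same is true of the event $\bigl|\log|\det C_-\det C'_-|\bigr|>\varepsilon n$.

Now take $Q=\wedge^k(A_{n-d}\cdots A_{d+1})$, which is independent of $C_\pm$ and $C'_\pm$. By the Borel--Cantelli lemma, almost surely
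$$\log|\det(V'^*A_n\cdots A_1V)|=\log\|Q\|+o(n)=nL_k+o(n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{band}.]
Let $V_j$ be the $D\times Nj$ matrix which embeds $\F^{Nj}$ as the last $j$ blocks of $\F^D$.

(a) Set $x_1=\ldots=x_p=0$ and regard $x_{p+1},\ldots,x_{n+d}\in\F^N$ as free variables. Let $v_i$ be the left-hand side of the $i$-th equation~(\ref{rec}). Consider the two linear maps sending the free variables to
$$(v_1,\ldots,v_n,x_{n+p+1},\ldots,x_{n+d})\quad\text{and}\quad(x_{p+1},\ldots,x_d,v_1,\ldots,v_n).$$
Both are block triangular, with determinants $\det T_n$ and $\prod_{i\le n}\det G_{i,d}$ respectively. The first composed with the inverse of the second preserves $v_1,\ldots,v_n$. When these vanish, it acts on the other coordinates by $V_q^*A_n\cdots A_1V_q$. Hence
$$|\det T_n|=|\det(V_q^*A_n\cdots A_1V_q)|\prod_{i=1}^n|\det G_{i,d}|,$$
where the first factor is $1$ if $q=0$. By Lemma~\ref{minor} and~(\ref{sym}), this factor has growth rate $L_{Nq}=L_{N\min(p,q)}$.

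By Gram--Schmidt orthogonalization, $\theta^N|\det G_{1,d}|^2$ is a product of independent gamma variables with shapes $\theta,2\theta,\ldots,N\theta$. Thus $\E\log|\det G_{1,d}|=\frac12\sum_{i=1}^N(\psi(\theta i)-\log\theta)$, and the law of large numbers finishes the proof.

(b) For $q=0$ the matrix $T_n^{-1}$ is block lower triangular. Its block $(i,j)$ with $i\ge j$ is
$$V_1^*A_i\cdots A_{j+1}V_1\,G_{j,d}^{-1}.$$
Lemma~\ref{minor} with $k=1$, applied to an entry of $V_1^*A_n\cdots A_2V_1$, gives $\liminf\frac1n\log\|T_n^{-1}\|\ge\gamma_1$.

For the opposite bound, note that $\gamma_1\ge0$ by~(\ref{sym}), and that $\gamma_1=\inf_r\frac1r\E\log\|A_r\cdots A_1\|$. Given $\varepsilon>0$, choose $r$ such that the independent variables $Y_a=\log\|A_{ar}\cdots A_{ar-r+1}\|$ have mean in $[0,r(\gamma_1+\varepsilon)]$. By the law of large numbers, all sums of consecutive $Y_a$ with $a\le n/r$ are at most $n(\gamma_1+\varepsilon)+o(n)$, uniformly. Each product $A_i\cdots A_{j+1}$ consists of such consecutive groups and fewer than $2r$ other factors. By integrability, the maxima of $\log^+\|A_i\|$ and $\log^+\|G_{i,d}^{-1}\|$ over $i\le n$ are $o(n)$, and so is $\log\|T_n\|$. Since $T_n^{-1}$ has $n^2$ blocks, we obtain $\log\|T_n^{-1}\|\le n(\gamma_1+\varepsilon)+o(n)$, and the claim follows.
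\end{proof}

\end{document}
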